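\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\C{\mathbb C}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\P{\mathbb P}
\newcommand{\w}{{\sf w}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tw}{\mathrm{tw}}

\begin{document}
\title{A mirror theorem for the whole cohomology of toric complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the small quantum connection of a Fano or Calabi-Yau complete intersection of nef toric divisors, taken on all of its cohomology, is the Gauss-Manin connection on the orbifold cohomology of its mirror. Orbifold versions of conjectures of Katzarkov-Kontsevich-Pantev follow for the Fano manifolds in this class. The main tool is a quantum Lefschetz theorem for non-ambient classes, which holds for every globally generated vector bundle.
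\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $Z$ be a projective toric manifold or, more generally, the orbifold of a projective simplicial toric variety with Gorenstein terminal singularities. Let $L_1,\dots,L_r$ be nef line bundles on the underlying variety such that $\rho:=-K_Z-\sum_jL_j$ is nef. Let $X\subset Z$ be the zero locus of a general section of $E:=\bigoplus_jL_j$. We assume that $X$ is non-empty of dimension $n\geq1$. This class contains the complete intersections of Givental \cite{Gi} and the maximal crepant models of the Calabi-Yau varieties of Batyrev-Borisov \cite{BB}.

Cohomology has complex coefficients, and for an orbifold it means Chen-Ruan cohomology. Put
\[\HH_k(X):=\bigoplus_{q-p=k}H^{p,q}(X).\]
The quantum connection preserves each $\HH_k(X)$. The mirror of $X$ is expected to be an $n$-dimensional space $Y$ with a function $\w_0$, which vanishes in the Calabi-Yau case. Mirror symmetry predicts that the quantum connection on $\HH_k(X)$ is the Gauss-Manin connection on the twisted de Rham cohomology of $(Y,\w_0)$ in degree $n+k$. This prediction, for all $k$, is the subject of this paper. We recall what is known in \S\ref{int kkp} and \S\ref{int amb}, and state the result in \S\ref{int main}.

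\subsection{The conjectures of Katzarkov-Kontsevich-Pantev}\label{int kkp}
For a Fano manifold and its mirror, Katzarkov-Kontsevich-Pantev \cite[Conjectures 3.6, 3.7, 3.11, 3.22(a)]{KKP} conjectured the following: the two connections are isomorphic, the connection of the mirror is special, and its two kinds of Hodge numbers satisfy
\begin{equation}\label{kkp}
f^{p,q}(Y,\w_0)=h^{p,q}(Y,\w_0)=h^{n-p,q}(X).
\end{equation}
We use the conventions of Shamoto \cite{Sh}. He introduced $\Z$-graded rescaling structures and showed that a Hodge-Tate condition implies both speciality and the first equality. He verified the condition for mirrors of del Pezzo surfaces and toric Fano threefolds. For further results on \eqref{kkp}, see \cite{LP}, \cite{Sab}, \cite{CP} and \cite{QZ}.

For toric complete intersections the natural mirror is an orbifold. Harder-Lee \cite{HL} proved $f^{p,q}=h^{n-p,q}(X)$ for its orbifold Hodge numbers, extending the duality of \cite{BB}. These two results concern the whole cohomology, but they compare only dimensions.

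\subsection{Mirror theorems for ambient classes}\label{int amb}
Givental's theorem \cite{Gi} describes the quantum connection on the ambient part of $H^\bullet(X)$, that is, on the image of $H^\bullet(Z)$. Iritani \cite{Ir} identified this part with a piece of the cohomology of the mirror, also for orbifolds. Reichelt-Sevenheck \cite{RS} and Mochizuki \cite{Mo} described it by intermediate extensions of hypergeometric systems.

The ambient part is contained in $\HH_0(X)$, and is often a small part of it. For complete intersections in projective space the remaining classes can be studied by monodromy (see \cite{ABPZ} and its references). When the $L_j$ are only nef, the remaining classes occur in many degrees, and the quantum product on them is not scalar. Borisov-Mavlyutov \cite{BM} and Borisov \cite{Bo2} proposed a model for the whole cohomology in the Calabi-Yau case: a sum over the faces of a cone, with a hypergeometric connection on each summand. To our knowledge, it has not been shown that such a model computes the Gromov-Witten invariants of non-ambient classes.

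\subsection{Main result}\label{int main}
Let $\sigma$ be the support of the fan of the total space of $E^\vee$. A triangulation of the dual cone gives a toric Calabi-Yau orbifold $\check X$ of dimension $n+2r$, and the rays of the fan give a function $\w$ on it. If the $L_j$ come from a nef partition, we also have the $n$-dimensional mirror $(Y,\w_0)$ of \cite{Gi}, \cite{Bo1}, \cite{HL}.

Let $\mathcal Q^k$ be the quantum connection on $\HH_k(X)$, pulled back by the mirror map (\S\ref{qdm}). Let $\mathcal G^\bullet$ denote orbifold twisted de Rham cohomology for the differential $\lambda d+d\w$ (\S\ref{gm}). Both are modules over $R[\lambda]$, where $R$ is a ring of functions of the coefficients of $\w$ (\S\ref{base}).

\begin{theorem}[Theorem \ref{main}]\label{intro}
For every $k\in\Z$, the following hold.
\begin{enumerate}
\item There is an isomorphism $\mathcal Q^k\simeq\mathcal G^{n+2r+k}(\check X,\w)$ of $R[\lambda]$-modules with connection, the direction of $\lambda$ included.
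\item If the $L_j$ come from a nef partition, then also $\mathcal Q^k\simeq\mathcal G^{n+k}(Y,\w_0)$.
\end{enumerate}
\end{theorem}

If $\rho$ is ample, then $R$ consists of algebraic functions and the statement is global. For $Z$ smooth, it follows that the mirror satisfies the Hodge-Tate condition, is special, and satisfies \eqref{kkp} (Corollary \ref{cor}). If $\rho=0$, then (2) identifies the A-model variation of complex Hodge structure on all of $H^\bullet(X)$ with that of the Batyrev-Borisov mirror family, as formal series at the large radius limit. In all cases the K\"ahler parameters are those coming from $Z$. We do not compare rational structures or pairings.

The proof does not use monodromy. We show that the two-point Gromov-Witten operators of $X$ are induced by endomorphisms of a complex of sheaves on an affine cone (\S\ref{lef}). The same endomorphisms act on $H^\bullet(Z)$, where the known mirror theorem computes them. The decomposition theorem then splits the quantum connection into one piece for each face of $\sigma$ (\S\ref{tor}). On the mirror it gives the same pieces with the same multiplicities (\S\ref{LG}).

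The use of correspondences over an affine base follows Braverman-Maulik-Okounkov \cite{BMO}. The piece for the face $\sigma$ itself is the narrow quantum $\mathcal D$-module which appears in quantum Serre duality \cite{IMM}, \cite{Sho}.

\section{Quantum Lefschetz theorem for non-ambient classes}\label{lef}

\subsection{Setting}
In this section, $Z$ is any smooth connected projective variety, $E$ is a globally generated bundle of rank $r$, and $X$ is the zero locus of a transverse section $f$.

We also allow $Z$ to be a projective toric orbifold, with $E$ pulled back from the coarse space. In that case, when we take cohomology or evaluate stable maps, an orbifold stands for the coarse space of its inertia stack. This is a rational homology manifold, and degrees on a sector are raised by twice its age. The involution at the second marking and the usual locally constant factors are absorbed into $\ev_2$ and the virtual class. With these conventions the arguments below apply to both cases.

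\subsubsection{Two-point operators}
For $0\neq d\in H_2(Z)$, put $\mathcal M:=\overline{\mathcal M}_{0,2}(Z,d)$. Let $F$ be the vector bundle on $\mathcal M$ with fiber $H^0(C,E)$ at a stable map with domain $C$. Evaluation gives surjections $F\to E_i:=\ev_i^*E$ for $i=1,2$. Let $F'$ be the kernel of the first one.

The section $f$ induces a section $f_F$ of $F$. Its zero locus is the moduli space $\mathcal M_X$ of stable maps to $X$ whose class in $Z$ is $d$. By \cite{KKrP} (see \cite{Ir} for orbifolds),
\begin{equation}\label{funct}
[\mathcal M_X]^\vir=\eu(F,f_F)\cap[\mathcal M]^\vir\in H_\bullet(\mathcal M_X),
\end{equation}
where $\eu(F,f_F)$ is the localized Euler class. Define operators on $H^\bullet(X)$ and on $H^\bullet(Z)$ by
\[\Gamma_d^X(\alpha):=\ev_{2*}(\ev_1^*\alpha\cap[\mathcal M_X]^\vir),\qquad
\Gamma_d^Z(\alpha):=\ev_{2*}(\ev_1^*\alpha\cdot\eu(F')\cap[\mathcal M]^\vir).\]
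For divisor classes $D$ and $\varsigma$ on $Z$, the divisor equation gives
\begin{equation}\label{star}
D\star_\varsigma=D+\sum_{d\neq0}(D\cdot d)\,e^{\varsigma\cdot d}\,\Gamma^X_d .
\end{equation}

\subsubsection{The affine cone}
Let $\hat X$ be the total space of $E^\vee$, and put $S:=\mathrm{Spec}\,\Gamma(\hat X,\mathcal O)$. The map $\pi:\hat X\to S$ is projective because $E$ is globally generated. Scaling the fibers contracts $S$ to a point $o$, and $\pi^{-1}(o)=Z$. The section $f$ is a function $W$ on $S$ of weight one. Put
\[K:=R\pi_*\C,\qquad A:=\{\mathrm{Re}\,W\leq0\}\subset S.\]

Let $g$ be a continuous section of a Hermitian vector bundle $G$ on a space $T$, and put $A_g:=\{\xi\in G^\vee\mid \mathrm{Re}\,\xi(g)\leq0\}$. The complement of $A_g$ is a bundle of half-spaces over $T\setminus g^{-1}(0)$. Hence the pull-back is an isomorphism
\begin{equation}\label{half}
H^\bullet_{g^{-1}(0)}(T)\simeq H^\bullet_{A_g}(G^\vee).
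\end{equation}
Its inverse is the pull-back by the section $g^\dagger:=\langle\cdot,g\rangle$ of $G^\vee$. In particular,
\begin{equation}\label{two}
H^\bullet(S,K)=H^\bullet(Z),\qquad H_A^\bullet(S,K)=H_X^\bullet(Z)=H^{\bullet-2r}(X)(-r).
\end{equation}
By scaling, $H^\bullet_A(S,K)$ is also the cohomology of the pair $(\hat X,W^{-1}(1))$. With this interpretation, the second identification respects Hodge structures.

\subsection{Gromov-Witten operators as endomorphisms of $K$}
The cup product with a divisor class $D$ is induced by a morphism $K\to K[2]$. The quantum corrections have the same property.

\begin{proposition}\label{corr}
For each $d\neq0$, there is an element $\Gamma_d\in\mathrm{Ext}^\bullet(K,K)$ which acts on the two spaces in \eqref{two} by $\Gamma^Z_d$ and $\Gamma_d^X$, respectively.
\end{proposition}

\begin{proof}
Regard $E_1^\vee$ and $E_2^\vee$ as subbundles of $F^\vee$, and put $B:=E_1^\vee\cap E_2^\vee$. The natural maps $p_i:E_i^\vee\to\hat X$ are proper.

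We first show that $\pi p_1=\pi p_2$ on $B$. A point of $B$ consists of a stable map from $(C,x_1,x_2)$ and covectors $\xi_i\in E^\vee_{x_i}$ which define the same functional on $H^0(C,E)$. Let $C_0$ be the chain of components of the coarse curve which joins $x_1$ to $x_2$. Since $E$ is globally generated, $H^0(C,E)\to H^0(C_0,E)$ is surjective. Thus $(\xi_1,-\xi_2)$ is killed by the second map in the exact sequence
\[H^0(C_0,E^\vee\otimes\omega_{C_0}(x_1+x_2))\longrightarrow E^\vee_{x_1}\oplus E^\vee_{x_2}\longrightarrow H^0(C_0,E)^\vee.\]
The bundle $\omega_{C_0}(x_1+x_2)$ is trivialized by a form with residues $1$ and $-1$. Hence $E^\vee|_{C_0}$ has a section with values $\xi_1$ and $\xi_2$. Its image is complete and connected, so $\pi$ contracts it.

Let $u\in H^\bullet_{E_1^\vee}(F^\vee)$ be $(-1)^{\mathrm{rk}F'}$ times the Thom class. Let $[E_2^\vee]$ be the flat pull-back of $[\mathcal M]^\vir$ to $E_2^\vee$. The class $u\cap[E_2^\vee]$ lies in the Borel-Moore homology of $B$, so it is a morphism $\C_B\to p_2^!\C_{\hat X}$ up to shift. Define $\Gamma_d$ as the composition, with shifts omitted,
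\[K\to R(\pi p_1)_*\C_B=R(\pi p_2)_*\C_B\to R(\pi p_2)_*p_2^!\C_{\hat X}\to K.\]
On cohomology with supports in a closed subset of $S$, it acts by
\[\alpha\mapsto p_{2*}\big(p_1^*\alpha\cap(u\cap[E_2^\vee])\big).\]
Without supports, $u$ is the pull-back of $\eu(F')$, and we obtain $\Gamma_d^Z$.

Now let $\alpha\in H^\bullet_A(S,K)$ correspond to $\alpha_0\in H_X^\bullet(Z)$. A Hermitian metric gives a splitting $F=E_1\oplus F'$ and a retraction $\varrho:F^\vee\to E_1^\vee$. Write $f_F=(\ev_1^*f,f')$. The class $\varrho^*p_1^*\alpha\cdot u$ is supported on $E_1^\vee\cap A_{f_F}$. It therefore defines $\beta\in H^\bullet_{A_{f_F}}(F^\vee)$, and $\Gamma_d\alpha=p_{2*}(\beta\cap[E_2^\vee])$. By \eqref{half}, $\beta$ is the pull-back of
\[(f_F^\dagger)^*\beta=\ev_1^*\alpha_0\cdot\eu(F',f')\in H^\bullet_{\mathcal M_X}(\mathcal M).\]
Here the sign in $u$ cancels the change of orientation under the antilinear map $F'\to F'^\vee$. Proper push-forward commutes with flat pull-back, so $\Gamma_d\alpha$ corresponds to
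\[\ev_{2*}\big(\ev_1^*\alpha_0\cdot\eu(F',f')\cap[\mathcal M]^\vir\big)\in H_\bullet(X).\]
Write $\alpha_0=\alpha_1\cdot\eu(E,f)$ with $\alpha_1\in H^\bullet(X)$. By the multiplicativity of localized Euler classes and \eqref{funct}, the last class is $\Gamma_d^X(\alpha_1)$.
\end{proof}

\subsection{Decomposition of the quantum product}
By the decomposition theorem, we can write
\begin{equation}\label{dec}
K\simeq\bigoplus_\theta M_\theta\otimes\mathcal P_\theta[-e_\theta].
\end{equation}
Here the $\mathcal P_\theta$ are pairwise non-isomorphic simple perverse sheaves, $e_\theta$ is the dimension of the support of $\mathcal P_\theta$, and $M_\theta$ is a graded vector space. For $\gamma\in\mathrm{Ext}^\bullet(K,K)$, let $\gamma_\theta\in\mathrm{End}(M_\theta)$ be its component along $\mathrm{id}_{\mathcal P_\theta}$. Put $V_\theta:=H_A^0(S,\mathcal P_\theta)$.

\begin{theorem}\label{QL}
We have $H^i_A(S,\mathcal P_\theta)=0$ for $i\neq0$, and
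\[H^j(X)\simeq\bigoplus_\theta M_\theta^{j+2r-e_\theta}\otimes V_\theta.\]
Under this isomorphism, a divisor class $D$ on $Z$ acts by $\bigoplus_\theta D_\theta\otimes\mathrm{id}$, and $\Gamma_d^X=\bigoplus_\theta(\Gamma_d)_\theta\otimes\mathrm{id}$.
\end{theorem}

\begin{proof}
The complex $R\Gamma_A\mathcal P_\theta$ is conic for positive real scalings, so its global cohomology is its stalk at $o$ \cite[\S3.7]{KS}. Its restriction to $W^{-1}(0)$ is the vanishing cycle complex of $\mathcal P_\theta$, in the normalization which is perverse \cite[Exercise VIII.13, \S10.3]{KS}.

Since $f$ is transverse, the critical locus of $W$ on $\hat X$ is $X\subset\pi^{-1}(o)$. Vanishing cycles commute with $R\pi_*$. Hence those of $K$, and of each summand $\mathcal P_\theta$, are supported at $o$. A perverse sheaf supported at a point lies in degree zero. This proves the vanishing, and the decomposition follows from \eqref{two}.

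An element of $\mathrm{Ext}^i(\mathcal P_\theta,\mathcal P_{\theta'})$ with $i>0$ maps $V_\theta$ to $H^i_A(S,\mathcal P_{\theta'})=0$. For $i\leq0$ the only non-zero elements are the scalars, with $i=0$ and $\theta=\theta'$. Hence every $\gamma\in\mathrm{Ext}^\bullet(K,K)$ acts by $\bigoplus_\theta\gamma_\theta\otimes\mathrm{id}$. We conclude by Proposition \ref{corr}.
\end{proof}

\section{Toric complete intersections}\label{tor}
We return to the setting of the introduction.

\subsection{Toric data}
\subsubsection{Cones and polytopes}
The total space $\hat X$ is a toric orbifold of dimension $m:=n+2r$. Let $N$ be its cocharacter lattice, $\Sigma$ its fan, and $v_1,\dots,v_s$ the primitive generators of the rays. We number them so that $v_1,\dots,v_r$ correspond to the fiber coordinates. The divisor classes $D_i\in H^2(Z)$ satisfy $D_j=-L_j$ for $j\leq r$ and $\sum_iD_i=\rho$. We identify a curve class $d$ with the relation $(D_i\cdot d)_i\in\Q^s$ among the $v_i$.

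Since the $L_j$ are nef, the support $\sigma$ of $\Sigma$ is a convex cone. It may contain lines. Its dual $\sigma^\vee$ is the cone over the Cayley polytope $P$ of the polytopes of the $L_j$. Since $\rho$ is nef, $\Sigma$ induces a triangulation of $\Delta:=\mathrm{conv}(0,v_1,\dots,v_s)$.

For a face $\theta$ of $\sigma$, let $\theta^\circ$ be its relative interior, and put $d_\theta:=\dim\theta$ and $e_\theta:=m-d_\theta$. The dual face of $\sigma^\vee$ is the cone over a face $P_\theta$ of $P$ of dimension $e_\theta-1$. The local $h^*$-polynomials $\ell^*(Q;t)=\sum_p\ell_p^*(Q)t^p$ of lattice polytopes \cite{St} are characterized by
\begin{equation}\label{loc}
h^*(Q;t)=\sum_{Q'\subset Q}\ell^*(Q';t)\,g([Q',Q];t).
\end{equation}
Here $Q'$ runs over all faces including the empty one, $h^*$ is the numerator of the Ehrhart series, and $g$ is the toric $g$-polynomial. We put $\ell^*_p:=0$ for $p\notin\Z$.

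\subsubsection{The base ring}\label{base}
Let $a_1,\dots,a_s$ be variables of degree one, and put $\partial_i:=a_i\partial/\partial a_i$. Put $\alpha_i:=-a_i$ for $i\leq r$ and $\alpha_i:=a_i$ for $i>r$. Define
\[\w:=\sum_i\alpha_ix^{v_i},\qquad \w_\theta:=\sum_{v_i\in\theta}\alpha_ix^{v_i}.\]
Fix a homogeneous polynomial $\delta(a)\neq0$ such that, wherever $\delta$ does not vanish, $\w$ is non-degenerate on the faces of $\Delta$ not containing $0$.

Consider the series $\sum_lc_la^l$ of bounded degree whose support lies in finitely many translates of the Mori cone of $Z$. The exponents have a fixed denominator, which is $1$ if $Z$ is smooth. Let $R$ be the ring of these series with $\delta$ inverted.

If $\rho$ is ample, the series are finite. Moreover, the faces in question are then simplices which contain no $v_i$ except their vertices, and we may take $\delta=1$.

\subsection{Brieskorn lattices of the faces}
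Consider the complex of logarithmic forms
\[C^\bullet_\theta:=\Big(\C[\theta\cap N]\otimes\textstyle\bigwedge^\bullet(\R\theta\cap N)\otimes R[\lambda],\ \lambda d+d\w_\theta\Big),\]
where $v\in N$ stands for the form $d\log x^v$. Its top cohomology $G_\theta$ is generated over $R[\lambda]$ by the $x^v$, $v\in\theta\cap N$, with the relations
\begin{equation}\label{rel}
\lambda\langle\xi,v\rangle x^v+\sum_{v_i\in\theta}\langle\xi,v_i\rangle\alpha_ix^{v+v_i}=0\qquad(\xi\in N^\vee).
\end{equation}
It carries the connection
\[\nabla_i=\partial_i+\lambda^{-1}\partial_i\w_\theta,\qquad
\nabla_{\lambda\partial_\lambda}=\lambda\partial_\lambda-\lambda^{-1}\w_\theta-d_\theta/2.\]

\begin{definition}
Let $\mathcal N_\theta\subset G_\theta$ be the submodule generated by the $x^v$ with $v\in\theta^\circ$. It is preserved by the connection.
\end{definition}

\begin{lemma}\label{kou}
The complex $C_\theta^\bullet$ is exact below the top degree. The module $G_\theta$ is projective over $R[\lambda]$, and its rank is the normalized volume $\vol(\Delta\cap\theta)$.
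\end{lemma}

\begin{proof}
The graded complex for the Newton filtration is the Koszul complex of the leading forms of the logarithmic derivatives of $\w_\theta$. At each $a$ with $\delta(a)\neq0$, it is exact below the top degree, and its top cohomology has dimension $\vol(\Delta\cap\theta)$ (\cite{Ko}, \cite[\S2]{AS}). Its homogeneous pieces are bounded complexes of finite free $\C[a^{\pm1},\delta^{-1}]$-modules, so they split. The assertions therefore hold for the graded complex after base change to $R[\lambda]$. They follow for $C_\theta^\bullet$, since the filtration is exhaustive and bounded below.
\end{proof}

\subsection{The summands}
Let $O_\theta\subset S$ be the orbit of $\theta$, and $S_\theta$ its closure. We have $\dim S_\theta=e_\theta$. By \cite{dCMM}, the decomposition \eqref{dec} holds for Hodge modules, with $\theta$ running over the faces of $\sigma$ and $\mathcal P_\theta=\IC(S_\theta)$. The space $M_\theta$ lies in even degrees and is of Tate type. We allow $M_\theta=0$.

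\subsubsection{The spaces $M_\theta$}
Write $v\in\sigma\cap N$ as $\sum_i\kappa_iv_i$, using the generators of the smallest cone of $\Sigma$ which contains it. If all $\kappa_i<1$, then $v$ is a box element, and it labels a sector with unit class $\mathbf 1_v$. We call $v$ \emph{reduced} if all $\kappa_i\leq1$. In this case we put
\[\phi_v:=\prod_{\kappa_i=1}D_i\cdot\mathbf 1_b\ \in H:=H^\bullet(Z)=H^\bullet(\hat X),\qquad b:=\sum_{\kappa_i<1}\kappa_iv_i.\]
Up to non-zero factors, these are the classes of the orbit closures in the sectors of $\hat X$.

Let $\hat X_\theta$ be the toric orbifold of the subfan of $\Sigma$ supported on $\theta$, in the lattice $\R\theta\cap N$. It is the preimage under $\pi$ of the toric slice transverse to $O_\theta$. Put $H_\theta:=H^\bullet(\hat X_\theta)$, and let $\res:H\to H_\theta$ be the restriction.

\begin{lemma}\label{M}
\begin{enumerate}
\item We have $\res\,\phi_v=0$ for $v\notin\theta$. The classes $\res\,\phi_v$ with $v\in\theta$ span $H_\theta$, and $\dim H_\theta=\vol(\Delta\cap\theta)$.
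\item The space $M_\theta$ is identified with the span of the $\res\,\phi_v$ with $v\in\theta^\circ$. Every $\gamma\in\mathrm{Ext}^\bullet(K,K)$ acts on $H_\theta$ compatibly with $\res$, preserves $M_\theta$, and acts there by $\gamma_\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $v\notin\theta$, the orbit closure does not meet $\hat X_\theta$. Each sector of $\hat X_\theta$ is a semi-projective simplicial toric variety. Its cohomology is spanned by orbit closures, and has dimension equal to the number of its fixed points. Its homology is spanned by the compact orbit closures. For these facts see \cite[\S\S2--3]{HS}. Summing over the sectors counts each maximal cone with its multiplicity, which gives (1).

Let $i$ be the inclusion of the fixed point into the slice, and consider the map $i^!\to i^*$ for the restriction of \eqref{dec} to the slice. It is an isomorphism on the summand of $\theta$. On every other summand it is zero, by the support and cosupport conditions for intersection complexes. Its image is therefore $M_\theta$. By naturality, $\gamma$ preserves this image and acts on it by $\gamma_\theta$.

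On the other hand, this map is the Poincar\'e duality map from the homology of the central fiber to $H_\theta$. The compact orbit closures are those of the cones which meet $\theta^\circ$. This gives (2).
\end{proof}

\subsubsection{The spaces $V_\theta$}
\begin{lemma}\label{V}
The space $V_\theta$ is a pure Hodge structure of weight $e_\theta$, and $h^{e_\theta-p,p}(V_\theta)=\ell_p^*(P_\theta)$.
\end{lemma}

\begin{proof}
Put $e:=e_\theta$. For $e=0$ both sides are $1$, and for $e=1$ both are $0$. Let $e\geq2$.

The cone $S_\theta$ is resolved by the total space of the dual of a nef line bundle on a projective toric manifold. Apply \eqref{two} and Theorem \ref{QL} to this resolution. We find that the cohomology of $(S_\theta,W^{-1}(1))$ with coefficients in $\IC(S_\theta)$ lies in degree zero and is pure of weight $e$. The same holds for all smaller orbit closures.

The direct image of $\Q_{O_\theta}[e]$ on $S_\theta$ has lowest weight part $\IC(S_\theta)$. Its other weight-graded pieces are sums of intersection complexes of smaller orbit closures with constant coefficients, since stabilizers are connected. Hence
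\[V_\theta=W_eH^e(O_\theta,W^{-1}(1)),\]
where $W_e$ denotes the weight filtration.

Write $O_\theta=T\times\C^*$ and $W=yf_\theta$, where $f_\theta$ is a general Laurent polynomial with Newton polytope $P_\theta$. Let $T_f\subset T$ be its zero locus. The Gysin sequence for $T\times\C^*\subset T\times\C$, together with \eqref{half}, gives the exact sequence
\[H^{e-2}(T)(-1)\to H^{e-2}(T_f)(-1)\to H^e(O_\theta,W^{-1}(1))\to H^{e-1}(T)(-1).\]
The last term has weight $2e$. Hence $V_\theta(1)$ is the weight $e-2$ part of the primitive cohomology of $T_f$. Its Hodge numbers are $h^{e-1-p,p-1}=\ell_p^*(P_\theta)$ by \cite{BB} and \cite[\S5]{BM}.
\end{proof}

\subsection{Hypergeometric series}
\subsubsection{Definition}
Following \cite{Gi} and \cite{Ir}, for $v\in\sigma\cap N$ we put
\[I_v:=\prod_ia_i^{D_i/\lambda}\ \sum_l\alpha^l\prod_{i=1}^s
\frac{\prod_{\nu\leq0,\ \nu\in l_i+\Z}(D_i+\nu\lambda)}{\prod_{\nu\leq l_i,\ \nu\in l_i+\Z}(D_i+\nu\lambda)}\ \mathbf 1_{b(l)}.\]
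Here $l\in\Q^s$ runs over the solutions of $\sum_il_iv_i=-v$ such that the $v_i$ with $l_i\notin\Z$ span a cone of $\Sigma$, and $b(l):=\sum_i(\lceil l_i\rceil-l_i)v_i$. We have $l_j\in\Z$ for $j\leq r$, because the $L_j$ are Cartier.

The term of $l$ vanishes unless the $v_i$ with $l_i\notin\Z_{\geq0}$ span a cone. In that case $l+\kappa$ lies in the Mori cone, where $v=\sum\kappa_iv_i$ as above. Moreover, the term is a multiple of $\phi_{v(l)}$ by a polynomial in the $D_i$ and $\lambda^{\pm1}$, where
\[v(l):=b(l)+\sum_{l_i\in\Z_{<0}}v_i.\]
The equation $v+\sum_{l_i>0}l_iv_i=\sum_{l_i<0}|l_i|v_i$ shows:
\begin{equation}\label{face}
\text{every face of $\sigma$ which contains $v(l)$ contains $v$.}
\end{equation}

We give degree one to $\lambda$ and degree $j$ to $H^{2j}$. Then $I_v$ is homogeneous of degree zero, and a termwise computation gives
\begin{equation}\label{gkz}
\lambda\partial_iI_v=\alpha_iI_{v+v_i},\qquad
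\lambda\langle\xi,v\rangle I_v+\sum_i\langle\xi,v_i\rangle\alpha_iI_{v+v_i}=0.
\end{equation}

\subsubsection{The mirror theorem for $Z$}
Let $\epsilon$ be the equivariant parameter for scaling $E$. Replace $D_j$ by $-L_j-\epsilon$ for $j\leq r$, and denote the resulting series by $I_v^\epsilon$. For a box element $b$ we have
\begin{equation}\label{serre}
\prod_{j\leq r}(-\lambda\partial_j)\,I_b^\epsilon=\eu_\epsilon(E)\,I_b^\tw .
\end{equation}
Here $I_b^\tw$ is the usual twisted $I$-function: in it, $\alpha^l$ is replaced by $a^l$, and the $j$-th factor for $j\leq r$ by $\prod_{\nu=1}^{-l_j}(L_j+\epsilon+\nu\lambda)$.

The coefficient of $\lambda^{-1}$ in $I_0^\tw$, divided by the coefficient of $\lambda^0$, is the mirror map $\varsigma$. Since $\rho$ is nef and all twisted sectors have age at least two, it takes values in untwisted classes of cohomological degree at most two. At $\epsilon=0$ it has the form
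\[\varsigma=\sum_iD_i\log a_i+g(a)+c(a).\]
Here $g$ is a divisor class with coefficients of degree zero, and $c$ is a scalar of degree one. Both are supported on non-zero effective classes. In particular, $g=0$ if $\rho$ is ample.

Let $\mathcal L$ be the fundamental solution at $\varsigma$ of the quantum connection of $Z$ twisted by $\eu_\epsilon$ and $E$. It is normalized so that $\mathcal L^{-1}(1)$ is the $J$-function.

\begin{theorem}[\cite{Gi}, \cite{CCIT}]\label{giv}
For every box element $b$, the series $\mathcal LI_b^\tw$ contains no negative powers of $\lambda$.
\end{theorem}

For smooth $Z$ only $b=0$ occurs, and this is Givental's theorem. In general, the extended twisted $I$-function lies on Givental's cone by \cite{CCIT}. The $I_b^\tw$ with $b\neq0$ are monomial multiples of its derivatives in the extended variables, so they lie in the tangent space. See also \cite[\S4]{Ir}.

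\subsubsection{Computation of the summands}
Define $D\star_\varsigma$ on $H$ by \eqref{star}, with $\Gamma_d^Z$ in place of $\Gamma_d^X$, and let scalars act as scalars. Put
\begin{equation}\label{conn}
\nabla_i:=\partial_i+\lambda^{-1}(\partial_i\varsigma)\star_\varsigma .
\end{equation}
By Proposition \ref{corr} and Lemma \ref{M}, this induces connections on $H_\theta\otimes R[\lambda]$ and $M_\theta\otimes R[\lambda]$.

The equivariant version of \eqref{conn} is conjugate under $\eu_\epsilon(E)$ to the twisted quantum connection, because $\eu_\epsilon(F)=\eu_\epsilon(F')\,\ev_1^*\eu_\epsilon(E)$. Hence the operator $\mathcal S:=\eu_\epsilon(E)\mathcal L^{-1}\eu_\epsilon(E)^{-1}$ satisfies $\partial_i\circ\mathcal S=\mathcal S\circ\nabla_i$. Write $\mathcal S=e^{\varsigma/\lambda}\sum_de^{\varsigma\cdot d}\mathcal S_d$ with $\mathcal S_0=1$. For an ample class $D$, the differential equation reads
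\[(D\cdot d)\lambda\,\mathcal S_d+[D,\mathcal S_d]=\sum_{d'\neq0}(D\cdot d')\,\mathcal S_{d-d'}\Gamma^Z_{d'}.\]
Since $D$ is nilpotent, $\mathcal S_d$ is a polynomial in $\lambda^{-1}$, $D$ and the $\Gamma^Z_{d'}$. In particular, $\mathcal S$ is regular at $\epsilon=0$. There, $\mathcal S^{\pm1}$ preserve every subspace of $H$ which is stable under $\mathrm{Ext}^\bullet(K,K)$.

\begin{lemma}\label{lattice}
At $\epsilon=0$, we have $\Phi_v:=\mathcal S^{-1}I_v\in H\otimes R[\lambda]$ for all $v\in\sigma\cap N$.
\end{lemma}

\begin{proof}
By homogeneity, it is enough to show that no negative powers of $\lambda$ occur. By the first equation of \eqref{gkz}, we may assume that $v=b$ is a box element.

Put $\Psi:=\mathcal S^{-1}I_b^\epsilon$. Its coefficients as a series in $a$ lie in $H[\epsilon,\lambda^{\pm1}]$. Let $\Psi_-$ be the part with negative powers of $\lambda$. By \eqref{serre} and Theorem \ref{giv}, the series $\prod_{j\leq r}(-\lambda\nabla_j)\Psi$ has no negative powers. The operators $\lambda\nabla_j$ do not create negative powers, so the same is true of $\prod_{j\leq r}(-\lambda\nabla_j)\Psi_-$.

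Suppose that $\Psi_-\neq0$. Take a monomial $a^l$ in it which is minimal for the degree given by an ample class, and take the lowest power of $\lambda$ in its coefficient. The resulting non-zero element of $H[\epsilon]$ is killed by $\prod_j(L_j+\epsilon)$. This is impossible, since that polynomial is monic in $\epsilon$.
\end{proof}

From now on $\epsilon=0$.

\begin{proposition}\label{narrow}
The map $x^v\mapsto\res\,\Phi_v$ is an isomorphism $G_\theta\simeq H_\theta\otimes R[\lambda]$, and it restricts to an isomorphism $\mathcal N_\theta\simeq M_\theta\otimes R[\lambda]$. It commutes with the $\nabla_i$, and it preserves degrees if the $x^v$ have degree zero.
\end{proposition}

\begin{proof}
The subspaces $\ker(\res)$ and $\res^{-1}(M_\theta)$ of $H$ are stable under $\mathrm{Ext}^\bullet(K,K)$, hence under the $D_i$ and $\mathcal S^{-1}$. We use \eqref{face} and Lemma \ref{M}. If $v\notin\theta$, then $v(l)\notin\theta$ for every term of $I_v$, and so $\res\,\Phi_v=0$. If $v\in\theta^\circ$, then each $v(l)$ lies either outside $\theta$ or in $\theta^\circ$, and so $\res\,\Phi_v\in M_\theta\otimes R[\lambda]$.

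By the first fact and \eqref{gkz}, the elements $\res\,\Phi_v$ satisfy \eqref{rel}. Thus the map is well defined, homogeneous and compatible with the $\nabla_i$. By the second fact, it sends $\mathcal N_\theta$ into $M_\theta\otimes R[\lambda]$.

For a reduced element $v=\sum\kappa_iv_i$, the term $l=-\kappa$ shows that
\[\alpha^\kappa\Phi_v=\phi_v+(\text{terms in $a^d$ with $d\neq0$ in the Mori cone}).\]
Choose reduced elements of $\theta^\circ$ which give a basis of $M_\theta$. Add reduced elements of $\theta$ to get a basis of $H_\theta$. The matrix of the corresponding elements $\alpha^\kappa\res\,\Phi_v$ in this basis is block triangular. The determinant of each diagonal block is homogeneous of degree zero. Since $\rho$ is nef, it does not involve $\lambda$. Its constant term is $1$, so it is a unit of $R$.

Hence both maps are surjective. The modules $G_\theta$ and $H_\theta\otimes R[\lambda]$ are projective of the same rank by Lemmas \ref{kou} and \ref{M}. Therefore both maps are injective as well.
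\end{proof}

\subsection{The quantum connection}\label{qdm}
Put $\mathcal Q^k:=\HH_k(X)\otimes R[\lambda]$. We equip it with the connection \eqref{conn}, now for the quantum product of $X$, and with
\[\nabla_{\lambda\partial_\lambda}:=\lambda\partial_\lambda+\mu-\lambda^{-1}(\rho+c)\star_\varsigma,\]
where $\mu=(j-n)/2$ on $H^j(X)$.

\begin{theorem}\label{A}
We have an isomorphism of $R[\lambda]$-modules with connection
\begin{equation}\label{sum}
\mathcal Q^k\simeq\bigoplus_{\theta\subset\sigma}\mathcal N_\theta^{\oplus\,\ell^*_{(k+e_\theta)/2}(P_\theta)}.
\end{equation}
\end{theorem}

\begin{proof}
By Theorem \ref{QL} and Lemma \ref{V}, the space $\HH_k(X)$ is the sum of the $M_\theta$ with these multiplicities. This decomposition is compatible with the operators $D$ and $\Gamma_d$. Proposition \ref{narrow} now gives an isomorphism compatible with the $\nabla_i$.

It remains to compare the operators $\nabla_{\lambda\partial_\lambda}+\sum_i\nabla_i$. We have $\sum_i\partial_i\varsigma=\rho+c$ and $\sum_i\partial_i\w_\theta=\w_\theta$. Hence these operators are $\lambda\partial_\lambda+\sum_i\partial_i+\mu$ on the left and $\lambda\partial_\lambda+\sum_i\partial_i-d_\theta/2$ on the right. On $M_\theta^{2j}\otimes V_\theta$ we have
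\[\mu=(2j+e_\theta-2r-n)/2=j-d_\theta/2.\]
Thus the two operators agree, because the isomorphism preserves degrees.
\end{proof}

\section{Landau-Ginzburg models}\label{LG}

\subsection{The Gauss-Manin connection}\label{gm}
Let $U$ be an orbifold with integral ages, and let $\w$ be a function on $U$ with coefficients in $R$. We put
\[\mathcal G^k(U,\w):=\bigoplus_b\mathbb H^{k-2\,\mathrm{age}(b)}\big(U_b,(\Omega^\bullet_{U_b}\otimes R[\lambda],\ \lambda d+d\w)\big),\]
where $U_b$ runs over the sectors and the forms are algebraic. On a summand $\mathbb H^j$, the connection is induced by the following operators on $p$-forms:
\[\nabla_i=\partial_i+\lambda^{-1}\partial_i\w,\qquad
\nabla_{\lambda\partial_\lambda}=\lambda\partial_\lambda-\lambda^{-1}\w-p+j/2.\]
This is the normalization of \cite[Appendix B]{Sh}. It is unchanged by the twist $(-1)[-2]$, which raises $p$ by one and $j$ by two. If $U$ varies smoothly with $a$, we use relative forms and the Gauss-Manin connection.

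Choose a regular triangulation of $P$ with vertices at lattice points. The cones over its simplices define a Gorenstein toric orbifold $\check X$, with a projective morphism
\[\check\pi:\check X\to\check S:=\mathrm{Spec}\,\C[\sigma\cap N].\]
The function $\w$ is regular on $\check S$, and hence on $\check X$. The orbit closures of $\check S$ are the $\check S_\theta=\mathrm{Spec}\,\C[\theta\cap N]$, of dimension $d_\theta$, and $\w|_{\check S_\theta}=\w_\theta$.

\subsection{Decomposition of the Gauss-Manin connection}
Embed $\check S$ in an affine space $\mathbb A$ by monomials which include the $x^{v_i}$, so that $\w$ extends linearly. Let $\mathcal E$ be a mixed Hodge module on $\check S$. Let $R_F\mathcal E$ be the Rees module, with parameter $\lambda$, of its filtered $\mathcal D_{\mathbb A}$-module. Put
\[\mathcal F(\mathcal E):=\big(\Gamma(\mathbb A,\Omega_{\mathbb A}^{\dim\mathbb A+\bullet}\otimes R_F\mathcal E)\otimes R,\ \lambda\nabla+d\w\big).\]
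This is an exact functor with values in complexes concentrated in degrees $\leq0$. It extends to the derived category and commutes with projective direct images \cite{Sa1}.

For a simplicial toric variety, the filtered de Rham complex of the constant Hodge module is the complex of orbifold forms \cite{Sa2}. Hence
\[\mathcal G^k(\check X,\w)=H^k\mathcal F(\check K),\qquad
\check K:=\bigoplus_b\check\pi_*\Q_{\check X_b}(-\mathrm{age}(b))[-2\,\mathrm{age}(b)].\]
For $\theta=\sigma$, statements close to the following lemma appear in \cite{RS} and \cite{Mo}.

\begin{lemma}\label{IC}
The complex $\mathcal F(\IC(\check S_\theta))$ has cohomology only in degree zero, where it is $\mathcal N_\theta$.
\end{lemma}

\begin{proof}
Let $\jmath$ be the inclusion of the open orbit of $\check S_\theta$, and put $\mathcal E_*:=\jmath_*\Q[d_\theta]$ and $\mathcal E_!:=\jmath_!\Q[d_\theta]$. Take a toric resolution with toric boundary $\partial$. On it, the filtered de Rham complexes of the two extensions are $\Omega^\bullet(\log\partial)$ and $\Omega^\bullet(\log\partial)(-\partial)$ \cite[\S3.11]{Sa1}.

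The bundles $\Omega^p(\log\partial)$ are trivial. The sheaves $\mathcal O$ and $\mathcal O(-\partial)$ have no higher cohomology, and their sections are $\C[\theta\cap N]$ and $\C[\theta^\circ\cap N]$. Thus $\mathcal F(\mathcal E_*)\simeq C_\theta^\bullet[d_\theta]$, and the image of $H^0\mathcal F(\mathcal E_!)\to H^0\mathcal F(\mathcal E_*)=G_\theta$ is $\mathcal N_\theta$.

We argue by induction on $d_\theta$. As in Lemma \ref{V}, the quotient $\mathcal E':=\mathcal E_*/\IC(\check S_\theta)$ is a successive extension of intersection complexes of smaller orbit closures with constant coefficients. By induction, $\mathcal F(\mathcal E')$ has cohomology only in degree zero. The same holds for $\mathcal F(\mathcal E_*)$ by Lemma \ref{kou}. The long exact sequence shows that it holds for $\IC(\check S_\theta)$, and that $H^0\mathcal F(\IC(\check S_\theta))$ injects into $G_\theta$.

Finally, $H^0\mathcal F$ is right exact and $\mathcal E_!\to\IC(\check S_\theta)$ is surjective. Hence the image is $\mathcal N_\theta$.
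\end{proof}

\begin{proposition}\label{B}
The module with connection $\mathcal G^{m+k}(\check X,\w)$ is isomorphic to the right hand side of \eqref{sum}.
\end{proposition}

\begin{proof}
By \cite{dCMM}, there are integers $n_{\theta,p}\geq0$ such that
\[\check K\simeq\bigoplus_{\theta,p}\big(\IC(\check S_\theta)[-d_\theta](-p)[-2p]\big)^{\oplus n_{\theta,p}}.\]
We compare the Poincar\'e polynomials of the stalks at a general point of $\check S_\theta$, with $t$ in degree two.

On the left we have the orbifold cohomology of the crepant model of the cone over $P_\theta$ given by the triangulation. Its Poincar\'e polynomial is $h^*(P_\theta;t)$ \cite{BD}. On the right, $\IC(\check S_{\theta'})[-d_{\theta'}]$ contributes $g([P_{\theta'},P_\theta];t)$ if $\theta'\supset\theta$, and zero otherwise. By \eqref{loc} and induction on $\dim P_\theta$, we obtain $n_{\theta,p}=\ell_p^*(P_\theta)$.

By Lemma \ref{IC}, each summand of type $(\theta,p)$ contributes $\mathcal N_\theta$ in degree $d_\theta+2p$. This degree is $m+k$ exactly when $p=(k+e_\theta)/2$. The connection is that of $\mathcal N_\theta$, by the invariance under $(-1)[-2]$ noted in \S\ref{gm}.
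\end{proof}

\subsection{The mirror of dimension $n$}\label{nef}
Assume that the rays $b_i$ $(i>r)$ of the fan of $Z$ are divided into sets $J_0,\dots,J_r$, such that $L_j=\sum_{i\in J_j}D_i$ for $j\geq1$. Put $L_0:=\sum_{i\in J_0}D_i$, which represents $\rho$. Let $P_j$ be the polytope of the divisor $L_j$.

By Borisov's duality \cite{Bo1}, the polytope $\mathrm{conv}(P_0,\dots,P_r)$ is reflexive. Let $\check Z$ be the orbifold of a projective crepant simplicial refinement of its face fan. The rays generated by points of $P_j$ give a nef Cartier divisor $\check L_j$. The corresponding line bundle is generated by $1$ and the $x^{b_i}$, $i\in J_j$. Put $\check Z^\circ:=\check Z\setminus\check L_0$.

The fan of the total space of $\bigoplus_{j\geq0}\mathcal O(-\check L_j)$ triangulates the Cayley cone of $P_0,\dots,P_r$, and $\sigma^\vee$ is a face of this cone. We may therefore take for $\check X$ the total space of $\bigoplus_{j\geq1}\mathcal O(-\check L_j)$ over $\check Z^\circ$. With fiber coordinates $y_j$, we then have
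\[\w=\w_0+\sum_{j=1}^ry_j\check f_j,\qquad \w_0=\sum_{i\in J_0}a_ix^{b_i},\qquad
\check f_j=\sum_{i\in J_j}a_ix^{b_i}-a_j.\]
By Bertini's theorem, we can choose $\delta$ so that the sections $\check f_j$ are transverse wherever $\delta(a)\neq0$. Let $Y\subset\check Z^\circ$ be their common zero locus. It is an orbifold of dimension $n$ which partially compactifies Givental's model. If $\rho=0$, then $\w_0=0$ and $Y$ is the Batyrev-Borisov mirror.

The following is a version for Rees modules of the comparison in \cite{DMSS}.

\begin{proposition}\label{red}
We have $\mathcal G^{k+2r}(\check X,\w)\simeq\mathcal G^k(Y,\w_0)$ as modules with connection.
\end{proposition}

\begin{proof}
The stabilizers act trivially on the fibers of the $\mathcal O(\check L_j)$. Hence the sectors of $\check X$ and $Y$ are obtained from those of $\check Z^\circ$ by taking total spaces and zero loci, and the ages agree. We may thus work on one sector.

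Take the direct image along the fibers of $\check X\to\check Z^\circ$. Locally, it is the Koszul complex of the commuting operators $\lambda\partial_{y_j}+\check f_j$ on $\mathcal O[y,\lambda]$. For the filtration by degree in $y$, their leading terms are the regular sequence $\check f_1,\dots,\check f_r$. The complex therefore has only top cohomology, with graded module $\mathcal O_Y[y,\lambda]$.

Use the $\check f_j$ as part of a coordinate system, and leave aside the twist by $\w_0$. The class of $dy_1\wedge\dots\wedge dy_r$ is killed by the $\check f_j$, and $\lambda\partial/\partial\check f_j$ acts as multiplication by $y_j$. So the top cohomology is the Rees module of the $\mathcal D$-module direct image of $\mathcal O_Y$. The identification takes a form $\eta$ on $Y$ to $\eta\wedge\bigwedge_j(dy_j\wedge d\check f_j)$, and does not depend on the local frame.

The computation remains valid with the parameters $a$ included among the coordinates. Twisting by $\w_0$ and taking hypercohomology, we get an isomorphism compatible with the $\nabla_i$. It raises both the form degree and the cohomological degree by $2r$, and the degree in $a$ by $r$. Hence it also commutes with $\nabla_{\lambda\partial_\lambda}+\sum_i\nabla_i=\lambda\partial_\lambda+\sum_i\partial_i-p+j/2$.
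\end{proof}

\subsection{Main theorem}
Theorem \ref{A} and Propositions \ref{B} and \ref{red} give the following.

\begin{theorem}\label{main}
For every $k\in\Z$, we have isomorphisms of $R[\lambda]$-modules with connection
\[\mathcal Q^k\ \simeq\ \bigoplus_{\theta\subset\sigma}\mathcal N_\theta^{\oplus\,\ell^*_{(k+e_\theta)/2}(P_\theta)}\ \simeq\ \mathcal G^{n+2r+k}(\check X,\w).\]
In the situation of \S\ref{nef}, these modules are also isomorphic to $\mathcal G^{n+k}(Y,\w_0)$.\qed
\end{theorem}

\section{Examples}
In this section, $Z$ is smooth and $\rho$ is ample. Then
\[c=\sum_da^d\,\frac{\prod_j(L_j\cdot d)!}{\prod_{i>r}(D_i\cdot d)!},\]
where $d$ runs over the classes with $\rho\cdot d=1$ and $D_i\cdot d\geq0$ for all $i>r$. Modulo $\lambda$, the operator $c_1(X)\star$ corresponds to multiplication by $\w_\theta-c$ on $\mathcal N_\theta$.

\subsection{Ample complete intersections}
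Assume that $r\geq1$ and that all $L_j$ are ample. Then $\pi$ is an isomorphism outside $Z$, so only $\theta=\sigma$ and $\theta=\{0\}$ contribute. The module $\mathcal N_{\{0\}}$ is the trivial connection of rank one. Hence $c_1(X)\star$ acts on the vanishing cohomology as the scalar $-c$. For a hypersurface of degree $n+1$ in $\P^{n+1}$, this is the known value $-(n+1)!\,q$, where $q$ is the Novikov variable.

\subsection{Blown-up hypersurfaces}
Let $Z$ be the blow-up of $\P^{n+1}$ along a linear subspace of codimension $h$, where $2\leq h\leq n$. Let $L_1$ be the pull-back of $\mathcal O(e)$, with $e+h\leq n+2$. Then $X$ is the blow-up of a hypersurface of degree $e$ along a linear section.

A third face contributes, with
\[\w_\theta=x_1+\dots+x_h+q^{-1}x_1\cdots x_h\]
after rescaling the coordinates. Here $q$ corresponds to a line contracted in $\P^{n+1}$. The space $V_\theta$ is, up to a Tate twist, the primitive cohomology of the center, and $\mathcal N_\theta$ has rank $h-1$. The eigenvalues of $c_1(X)\star$ on this summand are $(h-1)y-c$, where $y^{h-1}=-q$.

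For $n=e=h=2$, the surface $X$ is a quadric blown up at two points. We have $c=2q'$, where $q'$ corresponds to a line meeting the center. Let $E_1,E_2$ be the exceptional curves and $A_1,A_2$ the rulings. The theorem gives
\[c_1\star(E_1-E_2)=-(q+2q')(E_1-E_2),\qquad c_1\star(A_1-A_2)=-2q'(A_1-A_2).\]
Both formulas agree with the direct count of the six lines on $X$.

\appendix
\section{Consequences for the conjectures of Katzarkov-Kontsevich-Pantev}
Assume that $Z$ is smooth and $\rho$ is ample. Fix $a\in(\C^*)^s$, and put $\omega:=\sum_iD_i\log a_i$. Let $(U,{\sf u})$ be the pair $(\check X,\w-c(a))$. In the situation of \S\ref{nef}, with $\delta(a)\neq0$, we may also take $(U,{\sf u})=(Y,\w_0-c(a))$.

Consider the Gauss-Manin connections $\mathcal G^{\dim U+k}(U,\tau{\sf u})$ for $\tau\in\C^*$. Place the $k$-th one in degree $n+k$, and twist it as in \cite[Appendix B]{Sh}. Extend it over $\tau=0$ by the Deligne lattice, as in \cite[\S2.4.4]{Sh}. Denote the sum by $\mathcal H_{\sf u}$.

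\begin{corollary}\label{cor}
The connection $\mathcal H_{\sf u}$ is a rescaling structure, isomorphic to the Tate twisted quantum $\mathcal D$-module of $X$ at $\omega+c_1(X)\log\tau$. It satisfies the Hodge-Tate condition, its restriction to $\tau=1$ is special, and
\[f^{p,q}(\mathcal H_{\sf u})=h^{p,q}(\mathcal H_{\sf u})=h^{n-p,q}(X).\]
\end{corollary}

\begin{proof}
All the modules in Theorem \ref{main} are free, so their formation commutes with restriction to the line $\{\tau a\}$. On this line the potential is multiplied by $\tau$, and $\varsigma=\omega+c_1(X)\log\tau+\tau c(a)$. Twisting both sides by $\exp(-\tau c(a)/\lambda)$ gives the isomorphism for $\tau\neq0$.

The quantum $\mathcal D$-module is a nilpotent rescaling structure of Hodge-Tate type with the stated Hodge numbers. This is shown in \cite[Appendix A]{Sh} for $\omega=0$. The proof uses only the homogeneity of the quantum product and its limit at $\tau=0$, so it applies to every $\omega$. A nilpotent rescaling structure is recovered from its restriction to $\tau\neq0$ by the Deligne lattice, so the isomorphism extends. Speciality follows from the Hodge-Tate condition by \cite[\S2.4]{Sh}.
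\end{proof}

\begin{remark}
The conjectures in \cite{KKP} are stated for smooth tame compactified models, and the isomorphism of connections is expected there to come from homological mirror symmetry. Here, as in \cite{HL}, the mirror is an orbifold and its potential need not be proper. We construct the isomorphism directly, and make no claim about an equivalence of categories.
\end{remark}

\end{document}
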